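# Maxwell's conjecture holds for three point charges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that three point charges in $\mathbb R^3$ have at most four isolated equilibrium points, as Maxwell asserted in 1873. The best previous bound was six, for nondegenerate equilibria of positive charges. Our result holds for charges of arbitrary signs and magnitudes and for every potential $r^{-p}$ with $p>0$. For non-collinear charges it bounds all equilibria, with no nondegeneracy assumption, and it is sharp for every triangle and every choice of signs. The proof counts the zeros of an iterated Jacobian exactly, by combining a boundary degree with a sign identity. It uses no computer calculation.

## 1. Introduction

Let $n\ge2$, let $a_1,a_2,a_3\in\mathbb R^n$ be distinct, let $q_1,q_2,q_3$ be nonzero real numbers, and let $p>0$. An *equilibrium* is a critical point of
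$$V(x)=\sum_{j=1}^3\frac{q_j}{|x-a_j|^{p}}$$
in $\mathbb R^n\setminus\{a_1,a_2,a_3\}$. It is *nondegenerate* if the Hessian of $V$ is invertible there. The Coulomb case is $n=3$, $p=1$.

### Previous results

Maxwell [8, §113] asserted that $N$ point charges in $\mathbb R^3$ have at most $(N-1)^2$ isolated equilibria. Gabrielov, Novikov and Shapiro [6] formulated this as a conjecture. Arathoon, Ball and Kvalheim [1] recently disproved it for $N=5$. The first nontrivial case is $N=3$, where the conjectured bound is $4$. This case has remained open even for positive charges [7, 10]. The following was known.

- Three positive charges have at most $12$ nondegenerate equilibria, for every $p>0$ [6].
- In 2026, Gabrielov, D. Novikov, T. Novikov and Shapiro [7] lowered this bound to $6$. They left open whether six equilibria can occur.
- Tsai [11] proved the bound $4$ for three Coulomb charges of equal magnitude.
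- General bounds for $N$ charges are given in [4, 5, 6]. The bound of Enciso and Peralta-Salas [5] needs no nondegeneracy assumption. It gives $118$ for three non-collinear Coulomb charges of any signs.

### New results

**Theorem 1.** *Let $p>0$, and let $q_1,q_2,q_3$ be nonzero, of arbitrary signs.*

1. *If $a_1,a_2,a_3$ are not collinear, then $V$ has at most four equilibria, degenerate ones included. If there are four, they are all nondegenerate.*
2. *For every non-collinear triple, every $p$ and every choice of signs, there are charges with these signs which have exactly four equilibria.*
3. *If $a_1,a_2,a_3$ are collinear, then $V$ has at most four isolated equilibria when $n\ge3$, and at most four nondegenerate equilibria when $n=2$.*

*In particular, any three point charges in $\mathbb R^3$ have at most four isolated equilibria.*

We also determine the bifurcation diagram. The points $[q]=[q_1:q_2:q_3]\in\mathbb{RP}^2$ with nonzero coordinates form four open triangles. In $O_0$ all coordinates have the same sign. In $O_\nu$, for $\nu=1,2,3$, the sign of $q_\nu$ differs from the other two. Below, "saddle" and "extremum" refer to the restriction of $V$ to the plane of the charges.

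**Theorem 2.** *Fix $p>0$ and non-collinear $a_1,a_2,a_3$. Each $O_\nu$ contains a closed topological disc $W_\nu$, bounded by a simple closed curve which is smooth except for exactly three cusps, such that the following holds for $[q]\in O_\nu$.*

1. *If $[q]\in\operatorname{int}W_\nu$ and $\sum q_j\neq0$, there are exactly four equilibria. They are three saddles and one extremum, all nondegenerate.*
2. *If $[q]\notin W_\nu$ and $\sum q_j\ne0$, there are exactly two equilibria, both nondegenerate saddles.*
3. *If $[q]\in\partial W_\nu$, there is exactly one degenerate equilibrium, and there are at most two other equilibria.*

### The method

The viewpoint of iterated Jacobians comes from Bihan's Descartes' rule of signs for polynomial systems, and our degree count resembles the one in [2, §§5 and 12]. There the zeros of the iterated Jacobians of a Gale dual system [3] are controlled by a boundary degree. A pointwise identity gives the sign with which each boundary zero contributes to the degree. In the "coherent" case these signs agree, so the degree counts the boundary zeros without cancellation.

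The equilibrium equations form a system of a similar logarithmic type, $F(x)=[q]$. We show that the first Jacobian of $F$ vanishes on four ovals, one for each $O_\nu$. The next Jacobian vanishes on an oval at the cusps of $F$. We prove that all these zeros contribute with the same sign (Proposition 7), so a boundary degree shows that there are exactly three. A second sign identity (Proposition 8) shows that the image of the oval has no inflection in the coordinates $|q_j|^{1/(p+2)}$. These two facts force $F$ to be injective inside the oval. Hence $V$ has at most one extremum, and the Poincaré–Hopf theorem finishes the proof.

The Jacobian curve already appears, in other coordinates, in [6, 7]. There it is used with the Rolle–Khovanskii inequality, whose loss our injectivity argument avoids. Degrees and cusp counts are also used by Wang and Wang [12] for polynomial systems with five monomials. Our proof relies on no result of these papers, only on standard differential topology.

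## 2. Equilibria as fibres of a map

Until the last part of Section 6, the points $a_j$ are not collinear. Put $v_j=a_j-x$, $r_j=|v_j|$ and $w_j=q_jr_j^{-p-2}$. Then
$$\nabla V=p\sum_j w_jv_j,\qquad \operatorname{Hess}V=p\sum_jw_j\Big((p+2)\frac{v_jv_j^T}{r_j^2}-I\Big).$$

At an equilibrium, $S=\sum w_j$ is nonzero, since otherwise $\sum w_ja_j=0$ would be an affine dependence. So $x=\sum (w_j/S)a_j$ lies in the plane of the charges. The Hessian is the direct sum of the planar Hessian and the block $-pS\,I$ in the normal directions. We may therefore assume $n=2$.

Place the origin at the circumcentre of $a_1,a_2,a_3$, and let $R$ be the circumradius. Let $\lambda_j(x)$ be the barycentric coordinates of $x$. For every vector $h$,
$$\sum\lambda_j=1,\qquad \sum\lambda_jv_j=0,\qquad\sum d\lambda_j(h)\,v_j=h,\qquad \sum\lambda_jr_j^2=R^2-|x|^2.\tag{1}$$
On $U=\{\lambda_1\lambda_2\lambda_3\ne0\}$ define
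$$F(x)=[\lambda_1r_1^{p+2}:\lambda_2r_2^{p+2}:\lambda_3r_3^{p+2}],\qquad M(x)=\sum_j\lambda_j\frac{v_jv_j^T}{r_j^2},\qquad H=(p+2)M-I.$$
These objects do not depend on $q$. The matrix $M$ is symmetric and has trace $1$.

**Lemma 3.** *The equilibria are the points of $F^{-1}([q])$. At each of them the Hessian is a nonzero multiple of $H$. Moreover $dF_x=\Lambda_x\circ H(x)$, where $\Lambda_x$ is a linear isomorphism depending continuously on $x\in U$.*

*Proof.* We have seen that $x$ is an equilibrium exactly when $(w_j)$ is proportional to $(\lambda_j)$. In that case the Hessian is $pS\,H$.

Use logarithmic differentials to identify the tangent spaces of the $O_\nu$ with $\mathbb R^3/\mathbb R(1,1,1)$. Then $dF(h)$ is the class of the vector $\ell$ with
$$\ell_j=\frac{d\lambda_j(h)}{\lambda_j}-(p+2)\frac{v_j\cdot h}{r_j^2}.$$
By (1), $\sum\lambda_j\ell_jv_j=-Hh$. Up to scaling, $\sum\lambda_jv_j=0$ is the only linear relation among the $v_j$. Hence $\ell\mapsto-\sum\lambda_j\ell_jv_j$ is an isomorphism $\mathbb R^3/\mathbb R(1,1,1)\to\mathbb R^2$. Let $\Lambda_x$ be its inverse. ∎

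Put $D=\det M$. Then $D\le\frac14$, with equality exactly when $M=\frac12I$. Also
$$\det H=(p+2)^2(D-D_*),\qquad\text{where } D_*=\frac{p+1}{(p+2)^2}\in\big(0,\tfrac14\big).\tag{2}$$
So an equilibrium is a nondegenerate saddle if $D<D_*$, is degenerate if $D=D_*$, and is a nondegenerate extremum if $D>D_*$.

Let $\delta$ be twice the area of the triangle. Then $\det(v_1,v_2)=\pm\delta\lambda_3$, and cyclically. The Cauchy–Binet formula and (1) give
$$D=\sum_{i<j}\lambda_i\lambda_j\frac{\det(v_i,v_j)^2}{r_i^2r_j^2}=\delta^2\,\frac{\lambda_1\lambda_2\lambda_3\,(R^2-|x|^2)}{r_1^2r_2^2r_3^2}.\tag{3}$$
Three factors of the numerator vanish at $a_j$, so $D=O(r_j)$ there. At infinity $D=O(1/|x|)$. Thus $D$ extends continuously to $\mathbb R^2$, and $\{D\ge c\}$ is a compact subset of $U$ for each $c>0$.

A point $x$ with two negative barycentric coordinates lies outside the closed circumdisc. Indeed, one vertex is then a proper convex combination of $x$ and the other two vertices, while every vertex is an extreme point of the disc. Therefore (3) shows that $\{D>0\}$ is the disjoint union of the four open sets
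$$\Omega_0=\{\lambda_1,\lambda_2,\lambda_3>0\},\qquad \Omega_\nu=\{\lambda_j>0\text{ for }j\neq \nu,\ |x|>R\}\quad(\nu=1,2,3).$$
For $\nu\ge1$, the set $\Omega_\nu$ is the part of the open angle at $a_\nu$ lying beyond the circumcircle, and $\lambda_\nu<0$ on it. Polar coordinates centred at $a_\nu$ show that it is homeomorphic to $\mathbb R^2$, as is $\Omega_0$. In all four cases $F(\Omega_\nu)\subset O_\nu$.

Our goal is to prove that $F$ is injective on
$$K_\nu=\Omega_\nu\cap\{D\ge D_*\}.$$
In Sections 3–5 we fix $\nu$ and write $\Omega=\Omega_\nu$, $K=K_\nu$.

## 3. The first Jacobian

### An orthogonal basis

Let $x\in\Omega$. The matrix $M$ is positive definite of trace $1$, so its eigenvalues are $\frac1{k+1}$ and $\frac k{k+1}$ for some $k\ge1$. Let $(e,f)$ be a positively oriented orthonormal basis of eigenvectors for these eigenvalues, in this order.

We regard $\mathbb R^3$ as an algebra under componentwise multiplication, with unit $1=(1,1,1)$. Define $P,Q,m\in\mathbb R^3$ and a linear functional $\langle\cdot\rangle$ by
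$$\eta_j:=\frac{v_j}{r_j^2}=P_j\,e+\sqrt k\,Q_j\,f,\qquad m_j=(k+1)\lambda_jr_j^2,\qquad \langle g\rangle=\sum_jm_jg_j .$$
The weights $m_j$ are nonzero but need not be positive. We use the same bracket for triples of complex numbers, vectors or matrices. We also put $N=|\eta|^2=P^2+kQ^2$, so that $m_jN_j=(k+1)\lambda_j$.

By (1) and the definition of $M$, we have $\langle\eta\rangle=0$ and $\langle\eta\eta^T\rangle=(k+1)M$. Hence
$$\langle P\rangle=\langle Q\rangle=\langle PQ\rangle=0,\qquad\langle P^2\rangle=\langle Q^2\rangle=1.\tag{4}$$
Also $\langle1\rangle=(k+1)(R^2-|x|^2)\ne0$. Put $\varepsilon=1/\langle1\rangle$. Then $1,P,Q$ is an orthogonal basis for the bilinear form $\langle gg'\rangle$, and every $g\in\mathbb R^3$ satisfies
$$g=\varepsilon\langle g\rangle+\langle gP\rangle P+\langle gQ\rangle Q.\tag{5}$$

Define
$$A=\langle P^3\rangle,\quad B=\langle P^2Q\rangle,\quad C=\langle PQ^2\rangle,\quad E=\langle Q^3\rangle,$$
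$$X=A-3C,\qquad Y=3B-E,\qquad G=(k+2)B-kE=kY-2(k-1)B.$$
By (5),
$$P^2=\varepsilon+AP+BQ,\qquad PQ=BP+CQ,\qquad Q^2=\varepsilon+CP+EQ.\tag{6}$$

**Lemma 4.** *At every point of $\Omega$ we have $(X,Y)\ne(0,0)$.*

*Proof.* Let $Z=P+\mathrm iQ$. The vectors $\eta_j$ are nonzero and distinct, so the same holds for the complex numbers $Z_j$. By (4), $\langle Z\rangle=\langle Z^2\rangle=0$. Moreover $\langle Z^3\rangle=X+\mathrm iY$. The matrix $(Z_j^l)_{1\le l,j\le3}$ is invertible by the Vandermonde formula, and $m\neq0$. So $\langle Z^3\rangle\ne0$. ∎

### The derivative of $M$

Write a tangent vector at $x$ as
$$h=s\,e+\sqrt k\,t\,f,\qquad\text{so that}\qquad\eta\cdot h=sP+ktQ.$$
Put $\xi_j=d\lambda_j(h)/\lambda_j$. The third identity in (1) says that $\langle\xi\eta\rangle=(k+1)h$. The identity $\sum d\lambda_j=0$ says that $\langle\xi N\rangle=0$. We also have
$$\langle N\rangle=k+1,\qquad\langle NP\rangle=A+kC,\qquad\langle NQ\rangle=B+kE.$$
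So (5) gives
$$\xi=\xi_0+(k+1)(sP+tQ),\qquad \xi_0=-s(A+kC)-t(B+kE).\tag{7}$$

**Lemma 5.** *We have*
$$(k+1)\,e\cdot dM(h)e=k\,(Xs+Yt),\tag{8}$$
$$(k+1)\,f\cdot dM(h)e=\sqrt k\,\big(Gs+(2(k-1)C-X)\,t\big),\tag{9}$$
$$dD(h)=\frac{k(k-1)}{(k+1)^2}\,(Xs+Yt).\tag{10}$$

*Proof.* Differentiate the definition of $M$, using $dv_j(h)=-h$. This gives
$$(k+1)\,dM(h)=\big\langle(\xi+2\eta\cdot h)\,\eta\eta^T\big\rangle-h\langle N\eta\rangle^T-\langle N\eta\rangle h^T .$$
By (7), $\xi+2\eta\cdot h=\xi_0+(k+3)sP+(3k+1)tQ$. So the left side of (8) equals
$$\xi_0+(k+3)sA+(3k+1)tB-2s(A+kC)=ks(A-3C)+kt(3B-E).$$
The left side of (9), divided by $\sqrt k$, equals
$$(k+3)sB+(3k+1)tC-t(A+kC)-s(B+kE)=Gs+\big((2k+1)C-A\big)t,$$
and $(2k+1)C-A=2(k-1)C-X$. Finally $dM(h)$ has trace zero, so $dD(h)=\frac{k-1}{k+1}\,e\cdot dM(h)e$. ∎

The *turning* of a continuous closed family of lines in an oriented plane is the total change of its angle. It is an integer multiple of $\pi$ and is invariant under homotopy. A fixed invertible linear map multiplies it by the sign of the determinant.

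**Proposition 6.** *The set $K$ is a closed disc with smooth boundary $\Omega\cap\{D=D_*\}$. When $\partial K$ is traversed once clockwise, each of the eigenlines $\mathbb Re$ and $\mathbb Rf$ has turning $+\pi$.*

*Proof.* By Lemma 4 and (10), the critical points of $D$ in $\Omega$ are the points where $k=1$, that is, where $D=\frac14$. The sets $K(c)=\Omega\cap\{D\ge c\}$ are compact for $c>0$. So $D$ attains a maximum on $\Omega$, and this maximum is $\frac14$.

For $0<c'<c<\frac14$, the set $K(c)$ is therefore a nonempty compact surface with smooth boundary. The gradient flow makes it a deformation retract of $K(c')$ [9, Theorem 3.1]. Every path or homotopy in $\Omega\cong\mathbb R^2$ lies in some $K(c')$. Hence $K(c)$ is connected and simply connected, so it is a closed disc. The set $K(\frac14)$ is a nested intersection of these discs, so it is connected.

Identify $\mathbb R^2$ with $\mathbb C$, and put
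$$\zeta=(M_{11}-M_{22})+2\mathrm iM_{12}=\frac{k-1}{k+1}\,f^2 .$$
The zero set of $\zeta$ in $\Omega$ is $K(\frac14)$. At a zero we have $k=1$, and we may take $(e,f)$ to be the standard basis. Then (8) and (9) give
$$d\zeta(h)=(Xs+Yt)+\mathrm i(Ys-Xt)=(X+\mathrm iY)(s-\mathrm it).$$
So each zero is isolated and has index $-1$. By connectedness there is exactly one zero. Thus $\arg\zeta$ increases by $2\pi$ along the clockwise boundary of $K$, and $\arg f$ increases by $\pi$. ∎

## 4. Two sign identities on the boundary

On $\partial K$ the number $k$ is constant: by (2),
$$k=p+1>1.$$
By (10) and Lemma 4, the choice
$$(s,t)=(-Y,X)\tag{11}$$
defines a nonzero vector tangent to $\partial K$. Replacing $(e,f)$ by $(-e,-f)$ changes the signs of $X$ and $Y$, and leaves this vector unchanged. So (11) is a smooth vector field on $\partial K$. It is a positive multiple of the inward normal $\nabla D$ rotated by $+\pi/2$, so it runs clockwise.

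Let $x(\tau)$, $\tau\in\mathbb R$, be an integral curve, and let $L$ be its least period. Choose $(e,f)$ smoothly in $\tau\in\mathbb R$. A dot denotes $d/d\tau$.

Differentiating $Me=e/(k+1)$ gives $f\cdot\dot e=-\frac{k+1}{k-1}\,f\cdot\dot Me$. By (9) and (11), we get $\dot e=\sqrt k\,\omega f$ and $\dot f=-\sqrt k\,\omega e$, where
$$\omega=\frac{GY+X^2}{k-1}-2CX=\frac{X^2+kY^2}{k-1}-2(BY+CX).\tag{12}$$
Since $\dot\eta=-Nh+2(\eta\cdot h)\eta$ with $h=\dot x$, we obtain
$$\begin{aligned}\dot P&=s(P^2-kQ^2)+2kt\,PQ+k\omega Q,\\ \dot Q&=t(kQ^2-P^2)+2s\,PQ-\omega P.\end{aligned}\tag{13}$$
By (7), the weights satisfy
$$\dot m/m=\xi-2\eta\cdot h=\xi_0+(k-1)(sP-tQ).\tag{14}$$

### The zeros of $X$

On $\partial K$ the kernel of $dF$ is $\mathbb Re$, and $X$ is a positive multiple of $dD(e)$. Thus $X$ plays the role of the second Jacobian.

**Proposition 7.** *At every zero of $X$ on $\partial K$,*
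$$\dot X=Y\Big(\frac{3k}{k-1}Y^2+2(k-1)(\varepsilon+B^2+3C^2)\Big),\tag{15}$$
*and $Y\dot X>0$.*

*Proof.* At such a point
$$t=0,\qquad s=-Y,\qquad\omega=\frac{GY}{k-1},\qquad A=3C,\qquad E=3B-Y.$$
Differentiate $X=\langle P^3-3PQ^2\rangle$:
$$\dot X=\big\langle(\dot m/m)(P^3-3PQ^2)\big\rangle+3\big\langle(P^2-Q^2)\dot P\big\rangle-6\big\langle PQ\,\dot Q\big\rangle .$$
By (13) and (14), the three terms are, in order,
$$(k-1)s\,\langle P^4-3P^2Q^2\rangle,$$
$$3s\,\langle P^4-(k+1)P^2Q^2+kQ^4\rangle+3k\omega(B-E),$$
$$-12s\,\langle P^2Q^2\rangle+6\omega B.$$
Adding them gives
$$\dot X=sJ+3\omega G=Y\Big(\frac{3G^2}{k-1}-J\Big),\qquad J=(k+2)\langle P^4-6P^2Q^2\rangle+3k\langle Q^4\rangle.\tag{16}$$

The fourth moments follow from (4) and (6):
$$\langle P^4\rangle=\varepsilon+A^2+B^2,\qquad\langle Q^4\rangle=\varepsilon+C^2+E^2,\qquad\langle P^2Q^2\rangle=B^2+C^2=\varepsilon+AC+BE.$$
The two expressions for $\langle P^2Q^2\rangle$ come from writing the product as $(PQ)(PQ)$ and as $(P^2)(Q^2)$. Substituting $A=3C$ and $E=3B-Y$ in their equality gives
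$$\varepsilon=BY-2B^2-2C^2.\tag{17}$$
Hence
$$\langle P^4\rangle=BY-B^2+7C^2,\qquad\langle Q^4\rangle=Y^2-5BY+7B^2-C^2,$$
and therefore
$$J=3kY^2+(2-14k)BY+14(k-1)B^2-2(k-1)C^2 .$$
From $G=kY-2(k-1)B$ we get
$$\frac{3G^2}{k-1}=\frac{3k^2}{k-1}Y^2-12kBY+12(k-1)B^2.$$
Subtracting,
$$\frac{3G^2}{k-1}-J=\frac{3k}{k-1}Y^2+2(k-1)(BY-B^2+C^2).$$
By (17), $BY-B^2+C^2=\varepsilon+B^2+3C^2$. This proves (15).

By Lemma 4, $Y\ne0$. So it remains to show that $\varepsilon+B^2+3C^2\ge0$. This is immediate in $\Omega_0$, where $\varepsilon>0$. The following argument covers all four regions.

By (6), multiplication by $P$ has, in the basis $1,P,Q$, the matrix
$$\begin{pmatrix}0&\varepsilon&0\\1&A&B\\0&B&C\end{pmatrix}.$$
Its eigenvalues are the real numbers $P_1,P_2,P_3$. Take the traces of this matrix and of its square, with $A=3C$:
$$\sum P_j=4C,\qquad\sum P_j^2=2\varepsilon+2B^2+10C^2.$$
The inequality $(\sum P_j)^2\le3\sum P_j^2$ now gives $\varepsilon+B^2+3C^2\ge\frac23C^2\ge0$. ∎

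### The curvature of the image

Identify $O_\nu$ with the open simplex $\{y\in\mathbb R^3_{>0}:\sum y_j=1\}$ by the diffeomorphism
$$[q]\longmapsto\Big(\frac{|q_j|^{1/(p+2)}}{\sum_i|q_i|^{1/(p+2)}}\Big)_{j=1,2,3}.$$
The exponent $1/(p+2)$ is chosen to produce the cancellation in Proposition 8. In these coordinates $F$ becomes
$$\Psi=\frac{\psi}{\psi_1+\psi_2+\psi_3},\qquad\psi_j=|\lambda_j|^{1/(p+2)}\,r_j .$$

At a point of $\partial K$ we have $p+2=k+1$. So for an arbitrary vector $h=se+\sqrt k\,tf$, formula (7) gives
$$d\log\psi\,(h)=\frac{\xi}{k+1}-\eta\cdot h=\frac{\xi_0}{k+1}-(k-1)\,tQ.$$
Put $\bar Q=\sum\Psi_jQ_j$, and define $T\in\mathbb R^3$ by $T_j=\Psi_j(Q_j-\bar Q)$. The vector $T$ is tangent to the simplex. It is nonzero because $Q$ is not a constant vector. We obtain
$$d\Psi(h)=-(k-1)\,t\,T,\qquad\text{and in particular}\qquad\dot\Psi=-(k-1)\,X\,T.\tag{18}$$

**Proposition 8.** *The vectors $T$ and $\dot T$ are linearly independent for every $\tau$.*

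*Proof.* Fix $\tau$, and consider the linear functional $\phi(y)=\langle Py/\Psi\rangle$ on $\mathbb R^3$. By (4), $\phi(T)=\langle P(Q-\bar Q)\rangle=0$. By (18),
$$\dot T/\Psi=-(k-1)X(Q-\bar Q)^2+\dot Q-\dot{\bar Q}.$$
Using (4), (11) and (13), and then $C-A=-X-2C$ and (12), we find
$$\begin{aligned}\phi(\dot T)&=-(k-1)XC+X(kC-A)-2BY-\omega\\&=-X^2-2(CX+BY)-\omega\\&=-\frac{k}{k-1}\,(X^2+Y^2).\end{aligned}$$
This is nonzero by Lemma 4. Since $T\neq0$, the claim follows. ∎

## 5. Degree count and injectivity

**Lemma 9.** *The function $X$ has exactly three zeros in each period, and they are simple.*

*Proof.* Over one period the tangent line of $\partial K$ has turning $-2\pi$, by the theorem of turning tangents. The frame $(e,f)$ rotates by $+\pi$, by Proposition 6. In this frame the tangent vector has coordinates $(-Y,\sqrt kX)$, so the line spanned by this pair has turning $-3\pi$.

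The map $(X,Y)\mapsto(-Y,\sqrt kX)$ is a fixed linear map with positive determinant. Hence a continuous argument $\theta(\tau)$ of $X+\mathrm iY$ satisfies
$$\theta(\tau+L)=\theta(\tau)-3\pi.$$
So $\theta$ defines a map $\mathbb R/L\mathbb Z\to\mathbb R/\pi\mathbb Z$ of degree $-3$. The zeros of $X$ are the preimages of $\pi/2$. At each of them, Proposition 7 gives
$$\dot\theta=\frac{X\dot Y-Y\dot X}{X^2+Y^2}<0.$$
Thus each zero is simple and contributes $-1$ to the degree. There are therefore exactly three. ∎

**Lemma 10.** *For a suitable orientation of the plane of the simplex, a continuous angle $\vartheta(\tau)$ of $T(\tau)$ is strictly increasing and satisfies $\vartheta(\tau+L)=\vartheta(\tau)+\pi$.*

*Proof.* The angle is strictly monotone by Proposition 8.

By Lemma 3, we can write $d\Psi_x=\Lambda'_x\circ H(x)$. Here $\Lambda'_x$ is an isomorphism from $\mathbb R^2$ onto the plane $\{\sum y_j=0\}$, depending continuously on $x\in K$. On $\partial K$ the image of $H$ is $\mathbb Rf$, and by (18) the image of $d\Psi$ is $\mathbb RT$. So $\mathbb RT=\Lambda'_x(\mathbb Rf)$.

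Since $K$ is a disc, the loop $\Lambda'|_{\partial K}$ is homotopic through isomorphisms to a constant loop. By Proposition 6, the turning of $\mathbb RT$ is therefore $\pm\pi$. ∎

**Proposition 11.** *The map $F$ is a homeomorphism from $K$ onto a closed Jordan domain. The boundary of this domain is smooth except for exactly three cusps.*

*Proof.* Let $\gamma(\tau)=\Psi(x(\tau))$. We first prove the following claim.

> If $\tau_1<\tau_2<\tau_1+L$ and $\gamma(\tau_1)=\gamma(\tau_2)$, then $X$ has at least two zeros in $(\tau_1,\tau_2)$.

Suppose it has at most one. Let $\tau_0$ be that zero if it exists, and let $\tau_0=\tau_1$ otherwise. By Lemma 10, $|\vartheta(\tau)-\vartheta(\tau_0)|<\pi$ on $[\tau_1,\tau_2]$. So $\det(T(\tau_0),T(\tau))$, computed in the oriented plane of the simplex, has the sign of $\tau-\tau_0$.

The zeros of $X$ are simple. Hence $X(\tau)\det(T(\tau_0),T(\tau))$ has a constant nonzero sign on $(\tau_1,\tau_2)\setminus\{\tau_0\}$. By (18),
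$$\det\big(T(\tau_0),\gamma(\tau_2)-\gamma(\tau_1)\big)=-(k-1)\int_{\tau_1}^{\tau_2}X(\tau)\det\big(T(\tau_0),T(\tau)\big)\,d\tau\ne0.$$
This contradiction proves the claim.

Now suppose $\gamma$ has a double point, say $\gamma(\tau_1)=\gamma(\tau_2)$ with $\tau_1<\tau_2<\tau_1+L$. The claim applies to both $(\tau_1,\tau_2)$ and $(\tau_2,\tau_1+L)$. So $X$ has at least four zeros in a period, contrary to Lemma 9. Hence $\gamma$ is a Jordan curve.

By (18), $\gamma$ is regular except at the three zeros of $X$. At these zeros $\dot X\ne0$, so Proposition 8 shows that the second and third derivatives of $\gamma$ are linearly independent. These three points are therefore ordinary cusps.

On the connected set $\operatorname{int}K$ we have $\det H>0$. So $\Psi$ is a local diffeomorphism there, and its Jacobian has constant sign. For a point $y$ not on $\gamma$, the number of preimages of $y$ in $K$ is therefore the absolute value of the winding number of $\gamma$ about $y$. This number is $1$ inside $\gamma$ and $0$ outside.

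Finally, no interior point of $K$ maps to a point of $\gamma$. Otherwise $\Psi(K)$ would contain a neighbourhood of that point, and hence points outside $\gamma$. Thus $\Psi$ is a continuous bijection from the compact set $K$ onto the closed domain bounded by $\gamma$. ∎

## 6. Proofs of the theorems

### Non-collinear charges

Put $W_\nu=F(K_\nu)\subset O_\nu$, and let $[q]\in O_\nu$. By Lemma 3 and (2), an equilibrium which is not a nondegenerate saddle lies in $\{D\ge D_*\}$. It must lie in $K_\nu$, because the other three discs map into the other three triangles. Proposition 11 then gives the following.

**(∗)** *Apart from nondegenerate saddles, $V$ has exactly one equilibrium if $[q]\in W_\nu$, and none otherwise. This equilibrium is a nondegenerate extremum if $[q]\in\operatorname{int}W_\nu$, and is degenerate if $[q]\in\partial W_\nu$.*

Call $q$ *regular* if $\sum q_j\ne0$ and $[q]\notin\partial W_\nu$. Regular triples are dense.

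Let $q$ be regular. Near each $a_j$, and near infinity, the planar field $\nabla V$ is asymptotic to a nonvanishing radial field. So it has no zeros there, and it has winding number $+1$ on small circles around the $a_j$ and on large circles. All equilibria are nondegenerate, so there are finitely many. The Poincaré–Hopf theorem gives
$$\#\{\text{extrema}\}-\#\{\text{saddles}\}=1-3=-2.$$
With (∗), this proves parts 1 and 2 of Theorem 2.

Now let $q$ be arbitrary. By the implicit function theorem, any finite set of nondegenerate saddles persists under a small change of $q$. Approximating $q$ by regular triples shows that there are at most three nondegenerate saddles.

If $[q]\notin\operatorname{int}W_\nu$, we may choose the approximating triples outside the Jordan domain $W_\nu$. In that case there are at most two nondegenerate saddles. With (∗), these two bounds prove part 3 of Theorem 2 and part 1 of Theorem 1.

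Each $W_\nu$ has nonempty interior, so its interior contains a point $[q]$ with $\sum q_j\ne0$. The four values of $\nu$ and the symmetry $q\mapsto-q$ account for all eight choices of signs. This proves part 2 of Theorem 1.

### Collinear charges

Nondegenerate equilibria persist when one charge is moved slightly off the line. So there are at most four of them, for every $n\ge2$.

Let $n\ge3$. By rotational symmetry about the line of the charges, no equilibrium off this line is isolated. It remains to show that at most four equilibria lie on the line.

Identify the line with $\mathbb R$ so that $a_3=0$. Let $\sigma(z)=\operatorname{sign}(z)|z|^{-p-1}$, which is a multiplicative function. The equilibrium equation is $\sum q_j\sigma(x-a_j)=0$. Divide it by $\sigma(x)$ and put $y=1/x$. It becomes
$$g(y):=q_3+c_1\sigma(y-b_1)+c_2\sigma(y-b_2)=0,$$
where $b_j=1/a_j$ and $c_j=-q_j\sigma(a_j)\neq0$. We may assume $b_1<b_2$. We have
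$$g'(y)=-(p+1)\big(c_1|y-b_1|^{-p-2}+c_2|y-b_2|^{-p-2}\big).$$

If $c_1c_2>0$, then $g$ is strictly monotone on each of the three intervals of its domain. So it has at most three zeros.

If $c_1c_2<0$, the equation $g'=0$ prescribes the ratio $|y-b_1|/|y-b_2|$. It has one solution in $(b_1,b_2)$ and at most one outside. By Rolle's theorem, $g$ has at most two zeros in $(b_1,b_2)$, and at most three on the two outer rays together.

Suppose there are three zeros on the rays. Then two lie on one ray, with the only outer critical point strictly between them, and one lies on the other ray. All three are therefore simple. But $g$ tends to $q_3\ne0$ at both $\pm\infty$, and it tends to the same signed infinity as $y\uparrow b_1$ and as $y\downarrow b_2$. So the numbers of sign changes on the two rays have the same parity, a contradiction.

Hence $g$ has at most four zeros. This proves part 3 of Theorem 1. ∎
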